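\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{qrh}{Theorem (zero-free half-plane)}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{Metric Diophantine approximation by arbitrary subgroups of the torus: Catlin's problem in general form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $W$ be the set of points of $\R^d/\Z^d$ that lie within $\psi_i$ of $G_i$ for infinitely many $i$, where the $G_i$ are closed subgroups. The theorems of Khintchine--Groshev and Jarn\'{\i}k--Besicovitch and the conjecture of Catlin concern particular sequences of subgroups. We treat all sequences, without any monotonicity or regularity assumption. We determine the Hausdorff dimension of $W$ exactly, and give a criterion for its Lebesgue measure that is sharp up to a power of a logarithm in the radii. Both follow from a covering theorem: up to logarithms, the measure of a neighbourhood of any union of Galois orbits of torsion cosets is the cost of its cheapest cover by larger such orbits. The proof uses the recently established zero-free half-plane for Dirichlet $L$-functions.
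\end{abstract}

\section{Introduction}

Let $d\ge1$ and $\T^d=\R^d/\Z^d$. For $U\subset\T^d$, write $|U|$ for its Lebesgue measure and $U(\delta)$ for its open $\delta$-neighbourhood in the Euclidean metric. Unless stated otherwise, implied constants and the constants $C,C_0,C_1,\dots$ depend on $d$ only.

Take proper closed subgroups $G_1,G_2,\dots$ of $\T^d$, that is, kernels of non-zero integer matrices, and positive numbers $\psi_i\to0$. We ask how large the set of $x$ is for which
\begin{equation}\label{e:problem}
\dist(x,G_i)<\psi_i\qquad\text{for infinitely many } i .
\end{equation}
The classical theory of $m$ linear forms in $n$ variables is the case where $d=nm$ and the subgroups are $\{\mathbf X:\mathbf q\mathbf X\in\Z^m\}$ with $\mathbf q\in\Z^n\setminus\{0\}$. For these subgroups the answer is known. Completing work of Schmidt \cite{Sch} and Gallagher \cite{Gal}, Beresnevich and Velani \cite{BV} removed monotonicity from the Khintchine--Groshev theorem whenever $nm>1$, and allowed arbitrary functions of $\mathbf q$ when $m>1$. For $m=1$ the sum of the measures can diverge while the set is null \cite{DS}, because different subgroups share points. Catlin \cite{Cat} conjectured that nothing else can go wrong. This was proved by Koukoulopoulos and Maynard \cite{KM} and extended to linear forms by Ram\'{\i}rez \cite{Ram}.

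These results rest on explicit estimates for the overlap of two neighbourhoods. For general subgroups the overlap is governed by the short vectors of a lattice attached to the pair, and it varies erratically. There is also a second obstruction, since many of the $G_i$ may crowd into one subgroup of higher dimension. We show that, up to logarithms, there is no third.

Both obstructions can be expressed in the same language. Let $H\subset\T^d$ be a subtorus, possibly $\{0\}$ or $\T^d$, and let $\zeta$ be a torsion point whose image in $\T^d/H$ has order $q$. We call
$$
Y=\bigcup_{t\in(\Z/q\Z)^\times}(t\zeta+H)
$$
a \emph{torsion variety} of \emph{order} $q$. It is the Galois orbit of a torsion coset. Its volume in its own dimension is $\vol Y=\varphi(q)\vol H$, where $\vol\{0\}=1$. A torsion variety of dimension zero will be called an \emph{orbit}. Every closed subgroup is a finite union of torsion varieties. Hence \eqref{e:problem} is a special case of the condition defining
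$$
W(\psi):=\{x\in\T^d:\dist(x,Y_i)<\psi_i\ \text{ for infinitely many } i\},
$$
where $(Y_i)$ is any sequence of proper torsion varieties, $0<\psi_i\le1/16$ and $\psi_i\to0$.

A family $\cZ$ of torsion varieties \emph{covers} a family $\cY$ if each member of $\cY$ is contained in a member of $\cZ$. Put
$$
c(\cY,\delta):=\inf\Big\{\sum_{Z\in\cZ}\vol(Z)\,\delta^{\codim Z}\ :\ \cZ\text{ covers }\cY\Big\},
$$
and
$$
\cY_j:=\{Y_i:2^{-j-1}<\psi_i\le2^{-j}\},\qquad c_j:=c(\cY_j,2^{-j}).
$$
These numbers involve only volumes and inclusions. When $d=1$, the convergence of $\sum c_j$ is that of the Duffin--Schaeffer series.

\begin{theorem}\label{t:measure}
There is a constant $C$ such that, for all $(Y_i)$ and $(\psi_i)$ as above,
$$
|W(\psi)|=0\quad\text{if}\quad\sum_j c_j<\infty,
\qquad\qquad
\big|W\big(\psi|\log\psi|^{C}\big)\big|=1\quad\text{if}\quad\sum_j c_j=\infty .
$$
\end{theorem}

Because of the logarithm, Theorem \ref{t:measure} is not an exact criterion, and it does not contain the exact results quoted above. For Hausdorff dimension nothing is lost.

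\begin{theorem}\label{t:dim}
For all $(Y_i)$ and $(\psi_i)$ as above,
$$
\dim_{\rm H}W(\psi)=\limsup_{j\to\infty}\frac{\log(2^{jd}c_j)}{\log 2^j}.
$$
\end{theorem}

Both theorems come from the following statement at a single scale.

\begin{theorem}[covering theorem]\label{t:cover}
There is a constant $C_1$ with the following property. Let $U\subset\T^d$ be a Borel set, $0<\delta\le1/10$ and $0<\beta\le1$. Let $\cY$ be the family of all torsion varieties that have at least a proportion $\beta$ of their volume in $U$. Then
$$
c(\cY,\delta)\ll\Big(\frac{\log(1/\delta)}{\beta}\Big)^{C_1}|U(\delta)| .
$$
\end{theorem}

In particular, if $U$ is the union of an arbitrary family $\cY$, then
\begin{equation}\label{e:twosided}
\frac{c(\cY,\delta)}{\log^{C_1}(1/\delta)}\ll|U(\delta)|\ll c(\cY,\delta).
\end{equation}
The upper bound is the trivial one: a torsion variety $Z$ can be covered by $O(\vol(Z)\delta^{-\dim Z})$ balls of radius $\delta$.

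We give two illustrations. The first concerns approximation by geometric progressions modulo primes. For $d\ge2$ and a prime $p$, let $\cK_p$ consist of the points $a(1,\rho,\dots,\rho^{d-1})/p$ with $0<a<p$ and $0\le\rho<p$. Let $\cK(\psi)$ be the set of $x$ with $\dist(x,\cK_p)<\psi(p)$ for infinitely many $p$.

\begin{corollary}\label{c:korobov}
For every non-negative function $\psi$ on the primes that tends to zero,
$$
\dim_{\rm H}\cK(\psi)=\min\Big\{d,\ \inf\Big\{s>0:\sum_pp^2\psi(p)^s<\infty\Big\}\Big\}.
$$
The set $\cK(\psi)$ is null if $\psi(p)=p^{-3/d}/\log p$, and has full measure if $\psi(p)=p^{-3/d}(\log p)^C$ with $C$ large enough.
\end{corollary}

The second is a sieve. For a rational subspace $V\subset\R^d$, let $h(V)$ be the covolume of $V\cap\Z^d$ in $V$.

\begin{corollary}\label{c:sieve}
Let $0\le n\le d$, and let $\mathcal A$ be a set of primitive vectors in $\Z^d$ of length at most $B$ that reduces to at most $Ap^n$ points of $\mathbb P^{d-1}(\mathbb F_p)$ for each prime $p$. For every $0<\delta\le1/10$, the set $\mathcal A$ lies in a union of rational subspaces $V$ with
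$$
\sum_Vh(V)\,\delta^{-\dim V}\ll A\,(B/\delta)^{(n+2)/2}\log^C(B/\delta).
$$
\end{corollary}

This applies to the rational points of bounded height on any fixed projective variety of dimension $n$.

For a single orbit, statements in the spirit of \eqref{e:twosided} belong to the quantitative theory of Bilu's equidistribution theorem \cite{Bilu,DNS,DH}. The difficulty here is the interaction between different orbits. For $d=2$ this interaction is related to Young's large sieve for rationals \cite{You}. We do not estimate pairwise overlaps. Instead we show that many close pairs of points force approximate invariance under a subtorus. The idea of turning close pairs into extra invariance comes from measure rigidity; see \cite{EL,BLMV,EMV}. To implement it we use the fact that multiplication by small primes mixes $(\Z/q\Z)^\times$ rapidly. Under the generalised Riemann hypothesis this was observed in \cite{JMV}. It is now unconditional, by the preprint \cite{OAI}, which is our only deep input.

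The covering theorem is proved in \S\ref{s:cover}. In \S\ref{s:quant} we deduce an equidistribution theorem at small scales, and in \S\ref{s:metric} we prove Theorems \ref{t:measure} and \ref{t:dim}. The corollaries are proved in \S\ref{s:appl}.

\section{Preliminaries}

Let $Y$ be a torsion variety with subtorus $H$ and order $q$. Write $V_Y\subset\R^d$ for the tangent space of $H$, and $\nu_Y$ for normalised volume on $Y$. The \emph{height} of $Y$ is $h(Y)=q\vol H$. It is the covolume of the lattice
$$
Y^\perp:=\{b\in\Z^d:b\cdot y\in\Z\ \text{ for all }y\in Y\},
$$
which has index $q$ in $H^\perp$ and determines $Y$. So there are only finitely many torsion varieties of bounded height.

We use the following elementary facts freely. Two torsion varieties with the same subtorus are equal or disjoint. A torsion variety containing a torsion point contains its orbit. Multiplication by an integer prime to $q$ preserves $\nu_Y$. If $H'$ is a subtorus, then $Y+H'$ is a torsion variety and $\nu_{Y+H'}=\nu_Y*\nu_{H'}$. Finally, $\widehat\nu_Y(b)=0$ unless $b\in H^\perp$. In that case the evaluation of Ramanujan sums gives $|\widehat\nu_Y(b)|\le1/\varphi(e)$, where $e$ is the order of $b$ in $H^\perp/Y^\perp$.

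Let $\Lip(\delta)$ denote the set of functions $\T^d\to[-1,1]$ with Lipschitz constant at most $1/\delta$. The first lemma disposes of very large heights.

\begin{lemma}\label{l:height}
For every torsion variety $Y$ and $0<\delta<1$ there is a torsion variety $Y^\delta\supset Y$ of height at most $\delta^{-4d(d+1)}$ such that
$$
|\nu_Y(g)-\nu_{Y^\delta}(g)|\ll\delta\qquad(g\in\Lip(\delta)).
$$
If $Y\subset Z$ and $\delta$ is small enough in terms of $Z$ alone, then $Y^\delta\subset Z$.
\end{lemma}

\begin{proof}
Put $R=\delta^{-4d-4}$. Let $H'$ be the largest subtorus annihilated by all $b\in Y^\perp$ with $|b|\le R$, and let $Y^\delta=Y+H'$. These $b$ generate a subgroup of finite index in $(Y^\delta)^\perp$, so $h(Y^\delta)\le R^d$. If $Y\subset Z$ and $R$ exceeds the lengths of a basis of $Z^\perp$, then $Y^\delta\subset Z$.

If $b$ annihilates $H'$, then $\widehat\nu_Y(b)=\widehat\nu_{Y^\delta}(b)$. Otherwise $\widehat\nu_{Y^\delta}(b)=0$, and either $\widehat\nu_Y(b)=0$ or the order $e$ above satisfies $e|b|>R$. In all cases the two coefficients differ by $O((|b|/R)^{1/2})$. Convolving $g$ with a smooth bump of width $\delta^2$ changes it by $O(\delta)$ and gives a function with $\sum|b|^{1/2}|\widehat g(b)|\ll\delta^{-2d-1}$. The estimate follows.
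\end{proof}

The second lemma replaces a variety by a finite orbit.

\begin{lemma}\label{l:discrete}
Let $0<\delta\le1/10$ and $N\ge1/\delta$. Every torsion variety $Z$ of dimension $k$ and height at most $N$ contains an orbit $O_Z$ of order at most $N^{C}$ such that:
\begin{itemize}
\item[(a)] $\nu_Z$ and $\nu_{O_Z}$ are the laws of two random points that are within $\delta$ of each other with probability at least $1-\delta$;
\item[(b)] for $x\in\T^d$ and $r\ge\delta$, the proportion of points of $O_Z$ of the form $x+z$ with $z\in V_Z$ and $|z|\le r$ is $O(r^k/\vol Z)$;
\item[(c)] no other torsion variety of dimension $k$ and height at most $N$ contains $O_Z$.
\end{itemize}
\end{lemma}

\begin{proof}
For $k=0$ take $O_Z=Z$. Otherwise let $H$, $\zeta$, $q$ define $Z$. Since $H$ is a direct factor of $\T^d$, we may assume that $\zeta$ itself has order $q$. The lattice $\Gamma=V_Z\cap\Z^d$ has a basis $b_1,\dots,b_k$ of vectors of length $O(N)$. Let $M=\lceil CN^2\rceil$ with $C$ large, choose a prime $\ell\in(M^k,2M^k]$, and put
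$$
\eta=(b_1+Mb_2+\dots+M^{k-1}b_k)/\ell,\qquad\Gamma'=\Gamma+\Z\eta .
$$
Expansion in base $M$ shows that the curve $(\theta,M\theta,\dots,M^{k-1}\theta)$ is $O(1/M)$-dense in $\T^k$. This remains true when $\theta$ is restricted to $\ell^{-1}\Z$. Hence $\Gamma'$ has covering radius $O(N/M)$, which is at most $\delta$, and covolume $\vol(H)/\ell$.

Let $O_Z$ be the orbit of $\zeta+\eta$. As $\ell>q$, it consists of the points $t\zeta+t'\eta$ with $t$ a unit modulo $q$ and $t'$ a unit modulo $\ell$. If we also allow $t'=0$ and add a uniform point of the Voronoi cell of $\Gamma'$, we obtain $\nu_Z$. This proves (a). In (b) the admissible $z$ lie in one translate of $\Gamma'$, so there are $O(r^k\ell/\vol H)$ of them, while $\#O_Z=\varphi(q)(\ell-1)$.

For (c), suppose that $O_Z\subset Z'$ with $\dim Z'=k$ and $h(Z')\le N$. The lattice $(Z')^\perp$ has a basis of vectors of length $O(N)$. Each is integer-valued on $\Gamma'$, and so vanishes on $V_Z$ because $N^2/M$ is small. Thus $V_Z=V_{Z'}$ and $Z=Z'$.
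\end{proof}

We end this section with the arithmetic input.

\begin{qrh}[{\cite[Theorem 1.1]{OAI}}]
No Dirichlet $L$-function has a zero with $\Re s>7/8$.
\end{qrh}

Any fixed half-plane would serve our purpose. By the explicit formula \cite[Chapters 17 and 19]{Dav}, for every character $\chi$ modulo $q$ and $X\ge2$,
\begin{equation}\label{e:primes}
\sum_{t\le X,\ t\text{ prime}}\chi(t)\log t=\mathbf 1_{\chi=\chi_0}X+O\big(X^{7/8}\log^2(qX)\big).
\end{equation}

\begin{lemma}\label{l:mix}
Let $O$ be an orbit of order $q\le N$, and let $J\subset(T,2T]$ be an interval of length $T/p$, where $T\ge2$. Suppose that $\ve:=p\,T^{-1/8}\log^2(NT)$ is sufficiently small. Choose a prime $t\in J$ with probability proportional to $\log t$. Then, for all $\gamma:O\to\R$ and $g:\T^d\to[-1,1]$,
$$
\Ex_t\int\gamma(x)g(tx)\,d\nu_O(x)=\nu_O(\gamma)\,\nu_O(g)+O\big(\ve\|\gamma\|_{L^2(\nu_O)}\big).
$$
\end{lemma}

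\begin{proof}
By \eqref{e:primes}, $\Ex_t\chi(t)=\mathbf 1_{\chi=\chi_0}+O(\ve)$ for all $\chi$ modulo $q$. In particular $t$ divides $q$ with probability $O(\ve)$. For the remaining $t$, identify $O$ with $(\Z/q\Z)^\times$, expand $\gamma$ and $g$ in characters, and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{The covering theorem}\label{s:cover}

Theorem \ref{t:cover} will be deduced from the following proposition. For points at distance less than $1/2$, let $D(x,x')\in\R^d$ be the shortest vector representing $x'-x$. Put $E=20d+62$.

\begin{proposition}[close pairs]\label{p:pairs}
Let $N\ge10$, $0<r\le1/10$ and $0<\beta\le1$. Let $P$ be a union of distinct orbits $O_i$ of order at most $N$, and let $\omega$ be a measure on $P$ that is positive and constant on each orbit. Let $a:P\times P\to[0,\infty)$ be symmetric and supported on pairs with $0<\dist(x,x')\le r$. Suppose that
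\begin{equation}\label{e:pairs}
\sum_{x'}a(x,x')\le\omega(x)\quad(x\in P),\qquad\sum_{x,x'}a(x,x')\ge\beta\,\omega(P).
\end{equation}
Then there are a subtorus $H$, with tangent space $V$, and a probability vector $(\pi_i)$ such that:
\begin{itemize}
\item[(i)] if $\pi_i>0$, there are $x\in O_i$ and $x'\in P$ with $a(x,x')>0$ and $D(x,x')\in V$;
\item[(ii)] if $u\ge(\log N)^2/\beta$ and $g\in\Lip(u^Er)$, then
$$
\Big|\sum_i\pi_i\big(\nu_{O_i}(g)-\nu_{O_i+H}(g)\big)\Big|\ll1/u .
$$
\end{itemize}
\end{proposition}

The proof occupies \S\S\ref{s:extremal}--\ref{s:scales}.

\subsection{An extremal set of displacements}\label{s:extremal}

Let $\cD$ be the finite set of vectors $D(x,x')$ with $a(x,x')>0$, and write $\omega_i=\omega(O_i)$. To each non-empty $\cB\subset\cD$ with $\cB=-\cB$ attach the symmetric non-negative matrix
$$
A_\cB(i,i')=\frac1{\sqrt{\omega_i\omega_{i'}}}\sum_{\substack{x\in O_i,\ x'\in O_{i'}\\ D(x,x')\in\cB}}a(x,x'),
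$$
and let $\lambda(\cB)$ be its largest eigenvalue. Testing on the vector $(\sqrt{\omega_i})$ gives $\lambda(\cD)\ge\beta$.

If $\cB$ spans a space of dimension $k$, let $\Delta(\cB)$ be the largest $k$-volume of a parallelepiped spanned by $k$ vectors of $\cB$, and put
$$
v(\cB)=N^{(2d+1)k}\Delta(\cB).
$$
Each displacement is rational with denominator at most $N^2$, so $N^{-2k}\le\Delta(\cB)\le1$. Therefore $1\le v(\cB)\le N^{d(2d+1)}$. Moreover, passing to a subset with a smaller span divides $v$ by at least $N$.

Fix $\cB$ maximising $\lambda(\cB)v(\cB)^{-1/\log N}$, and write $\lambda=\lambda(\cB)$. Then $\lambda\gg\beta$, and
\begin{equation}\label{e:gap}
\lambda(\cB')\le2^{-1/\log N}\lambda\qquad\text{whenever}\qquad v(\cB')\le\tfrac12v(\cB).
\end{equation}
Let $V$ be the span of $\cB$, let $k=\dim V$, and let $H$ be the corresponding subtorus. As a basis of $V$ take $k$ vectors of $\cB$ that realise $\Delta(\cB)$. Determinants and the supremum norm $\|\cdot\|$ on $V$ will refer to this basis. By Cramer's rule $\|D\|\le1$ for all $D\in\cB$. Also $|z|\le dr\|z\|$ for all $z\in V$.

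Let $(\phi_i)$ be a non-negative unit eigenvector of $A_\cB$ with eigenvalue $\lambda$. Define
$$
\pi_i=\phi_i^2,\qquad f=\phi_i/\sqrt{\omega_i}\ \text{ on }O_i,\qquad\mu=\sum_i\pi_i\nu_{O_i}=f^2\omega .
$$
Put $b(x,x')=\lambda^{-1}a(x,x')f(x)f(x')$ if $D(x,x')\in\cB$, and $b(x,x')=0$ otherwise. By the eigenvector equation, $b$ is a symmetric probability measure on pairs, and under it $x\in O_i$ with probability $\pi_i$. This already proves (i).

Write the marginal of $b$ as $\gamma\mu$. By the Cauchy--Schwarz inequality and \eqref{e:pairs},
\begin{equation}\label{e:L2}
\int\gamma^2d\mu\le\frac1{\lambda^2}\sum_x\frac1{\omega(x)}\Big(\sum_{x'}a(x,x')f(x')\Big)^2
\le\frac1{\lambda^2}\sum_{x,x'}a(x,x')f(x')^2\le\frac1{\lambda^2}\ll\frac1{\beta^2}.
\end{equation}

Now construct random pairs $(x_1,x_1'),(x_2,x_2'),\dots$ as follows. The first has law $b$. Given the first $m$, the next has law $b$ conditioned on $x_{m+1}$ lying in the orbit of $x_m'$. This is a stationary Markov chain. Put $D_m=D(x_m,x_m')$.

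\begin{lemma}\label{l:span}
With probability $1-O(2^{-n/\log N})$, some $k$ of the vectors $D_1,\dots,D_n$ have determinant at least $1/4$ in absolute value.
\end{lemma}

\begin{proof}
Let $\cB'\subset\cB$ be symmetric. When we sum over sequences of orbits the factors $\phi_i$ telescope, so the probability that $D_1,\dots,D_n$ all lie in $\cB'$ is at most
$$
\lambda^{-n}\langle\phi,A_{\cB'}^n\phi\rangle\le(\lambda(\cB')/\lambda)^n .
$$
Divide the cube $\|z\|\le1$ into $O(1)$ small cells. Suppose that all determinants formed from $D_1,\dots,D_n$ are less than $1/4$ in absolute value. Let $\cB'$ consist of those $D\in\cB$ for which $D$ or $-D$ shares a cell with one of these vectors. If the cells are small enough, all determinants formed from $\cB'$ are at most $1/2$ in absolute value. Hence $v(\cB')\le v(\cB)/2$, whether or not $\cB'$ spans $V$. There are $O(1)$ possibilities for $\cB'$, and \eqref{e:gap} applies to each.
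\end{proof}

\subsection{Almost invariance at one scale}

\begin{lemma}\label{l:onescale}
Let $u\ge(\log N)^2/\beta$ and $S=u^E$. Suppose that $g:\T^d\to[-1,1]$ is continuous and satisfies $|g(y+z)-g(y)|\ll\|z\|/S$ for all $y\in\T^d$ and $z\in V$. Then
$$
|\mu(g(\cdot+z))-\mu(g)|\ll1/u\qquad(z\in V,\ \|z\|\le uS).
$$
\end{lemma}

\begin{proof}
We may assume that $u$ is large. Put $n=\lceil u\rceil$, $p=\lceil u^4\rceil$ and $T=u^2S$, and let $\ve$ be as in Lemma \ref{l:mix}. Since $\log^2(NT)/\beta\ll u^2$, the choice of $E$ gives
\begin{equation}\label{e:param}
\ve\,(np)^{d/2}/\beta\ll u^{6+5d/2-(E+2)/8}=u^{-2}.
\end{equation}
Let $\tau_1,\tau_2,\dots$ be uniform on $(T,2T]$, independent of each other and of the chain. Given all of these, let $y$ and $y'$ be uniform on the orbits of $x_1$ and $x_1'$ respectively. Put
$$
e_m=\Ex\,g(y+\tau_1D_1+\dots+\tau_mD_m),
$$
so that $e_0=\mu(g)$. We claim that
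\begin{equation}\label{e:step}
|e_{m+1}-e_m|\ll u^{-2}\qquad(0\le m<n).
\end{equation}

Cut $(T,2T]$ into $p$ equal intervals $J$, with left endpoints $\tau_J$. Fix one of them, and let $t\in J$ be a random prime as in Lemma \ref{l:mix}, independent of everything else. Let $\xi\in V$ be any function of the chain and of the $\tau$'s with $\|\xi\|\le2nT$. We first show that
\begin{equation}\label{e:forget}
\Ex\,g(tx_1+\xi)=\Ex\,g(y+\xi)+O(u^{-2}).
\end{equation}
Round the coordinates of $\xi$ to multiples of $T/p$. This changes both sides by $O(T/(pS))=O(u^{-2})$, and $\xi$ now takes $O((np)^d)$ values $z$. For each of them, let $\gamma_z\mu$ be the law of $x_1$ restricted to the event $\xi=z$. Then $\gamma_z\ge0$ and $\sum_z\gamma_z=\gamma$. Apply Lemma \ref{l:mix} to $\gamma_z$ and $g(\cdot+z)$ on each orbit. The main terms add up to $\Ex\,g(y+\xi)$, and the errors add up to
$$
\ll\ve\sum_z\|\gamma_z\|_{L^2(\mu)}\ll\ve\,(np)^{d/2}\|\gamma\|_{L^2(\mu)}\ll u^{-2},
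$$
by \eqref{e:L2} and \eqref{e:param}. This proves \eqref{e:forget}. Since $x_1'$ also has law $\gamma\mu$, the same estimate holds with $x_1'$, $y'$ in place of $x_1$, $y$.

Let $\Sigma=\tau_2D_2+\dots+\tau_{m+1}D_{m+1}$. By stationarity, $e_m=\Ex\,g(y'+\Sigma)$. We have $tx_1'=tx_1+tD_1$ and $\|(t-\tau_J)D_1\|\le T/p$. Thus, with an error $O(u^{-2})$ at each step,
$$
e_m\approx\Ex\,g(tx_1'+\Sigma)\approx\Ex\,g(tx_1+\tau_JD_1+\Sigma)\approx\Ex\,g(y+\tau_JD_1+\Sigma).
$$
The average of the last expression over $J$ is $e_{m+1}+O(u^{-2})$, and \eqref{e:step} follows.

Summing \eqref{e:step} gives
\begin{equation}\label{e:walk}
\mu(g)=\Ex\,g(y+\tau_1D_1+\dots+\tau_nD_n)+O(1/u),
\end{equation}
and the same holds for $g(\cdot+z)$. The exceptional event in Lemma \ref{l:span} has probability $O(2^{-\sqrt u})$. Outside it, choose $k$ indices as in that lemma, and condition on everything except the corresponding $\tau$'s. The sum in \eqref{e:walk} is then uniform on a parallelepiped with edges $O(T)$ and volume $\gg T^k$. Translation by $z$ changes this law by $O(\|z\|/T)=O(1/u)$ in total variation. The lemma follows.
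\end{proof}

\subsection{Passing through all scales}\label{s:scales}

Let $u$ and $g$ be as in (ii). Put
$$
u_0=u,\qquad u_{m+1}=u_m^{1+1/E},\qquad S_m=u_m^E,
$$
so that $S_{m+1}=u_mS_m$. Let $g_0=g$, and let $g_{m+1}$ be the average of $g_m(\cdot+z)$ over the cube $\|z\|\le S_{m+1}$ in $V$.

Each $g_m$ satisfies the hypothesis of Lemma \ref{l:onescale} with $S=S_m$, uniformly in $m$. For $m=0$ this follows from $|z|\le dr\|z\|$. For $m\ge1$ it holds because $g_m$ is the average of a function bounded by $1$ over a cube of side $2S_m$. Hence
$$
|\mu(g_{m+1})-\mu(g_m)|\ll1/u_m,
$$
and $\sum1/u_m\ll1/u$. Finally $g_m\to g*\nu_H$ uniformly, as one sees first for characters and then by approximation. This proves (ii), and with it Proposition \ref{p:pairs}.

\subsection{Proof of Theorem \ref{t:cover}}

Assume that $U$ is non-empty. With $C_0$ large, put
$$
L=\frac{\log(1/\delta)}\beta,\qquad u=C_0L^2,\qquad K=u^E+3,\qquad r_k=K^k\delta,\qquad\beta_k=2^{-k}\beta .
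$$
If $r_d>1/10$, then $1\ll K^{d^2}\delta^d\ll K^{d^2}|U(\delta)|$, and the cover $\{\T^d\}$ suffices. So suppose that $r_d\le1/10$. In particular $\delta\le\beta/C_0$.

Call a torsion variety $Z$ of dimension $k$ \emph{heavy} if $\nu_Z(U(r_k))\ge\beta_k$. Every member of $\cY$ is heavy, and a strict inclusion of torsion varieties raises the dimension. Hence the maximal heavy varieties cover $\cY$. Let $\cZ_k$ be the set of those of dimension $k$. It is enough to prove that
\begin{equation}\label{e:goal}
\sum_{Z\in\cZ_k}\vol Z\ll\beta^{-1}r_k^{\,k}\,\delta^{-d}|U(\delta)|\qquad(0\le k\le d).
\end{equation}

Fix $k$ and write $r=r_k$. Let $Z\in\cZ_k$. Lemma \ref{l:height}, applied to $\max\{0,1-\dist(\cdot,U(r))/\delta\}$, gives $\nu_{Z^\delta}(U(2r))\ge\beta_k/2$. So $Z^\delta$ would be heavy if its dimension exceeded $k$. By maximality $Z=Z^\delta$, and $h(Z)\le\delta^{-4d(d+1)}$. Thus $\cZ_k$ is finite, and we may suppose that it is non-empty.

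Lemma \ref{l:discrete} provides distinct orbits $O_Z$, $Z\in\cZ_k$, of order at most $\delta^{-C}$, with
\begin{equation}\label{e:orbitheavy}
\nu_{O_Z}(U(2r))\ge0.9\,\beta_k .
\end{equation}
Let $P$ be their union and let $\omega=\sum_Z\vol(Z)\,\nu_{O_Z}$. The left side of \eqref{e:goal} is $\omega(P)$.

Partition $\T^d$ into equal cubes of diameter at most $r$ and side $\gg r$, and keep only the cubes $Q$ that meet $U(2r)$. Considering a maximal $r$-separated subset of $U$, we see that there are $O(\delta^{-d}|U(\delta)|)$ of them.

For $x,x'\in P\cap Q$, write $x\sim x'$ if both lie in the same $O_Z$ and $D(x,x')\in V_Z$. In particular $x\sim x$. Define
$$
a(x,x')=\frac{\omega(x)\omega(x')}{\omega(Q)}
$$
if $x,x'$ lie in the same retained cube $Q$ and $x\not\sim x'$. Put $a(x,x')=0$ otherwise. The first condition in \eqref{e:pairs} is clear. By Lemma \ref{l:discrete}(b), the points $x'\sim x$ have total mass $O(r^k)$. Therefore
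$$
\sum_{x,x'}a(x,x')\ge\sum_Q\big(\omega(Q)-O(r^k)\big)\ge0.9\,\beta_k\,\omega(P)-O\big(r^k\delta^{-d}|U(\delta)|\big).
$$
If the left side is less than $\beta_k\omega(P)/2$, then \eqref{e:goal} follows. We show that the alternative is impossible.

In that case Proposition \ref{p:pairs} applies with $\beta_k/2$ in place of $\beta$, and our $u$ is admissible when $C_0$ is large. Apply (ii) to
$$
g=\max\{0,\,1-\dist(\cdot,U(2r))/(u^Er)\}.
$$
By \eqref{e:orbitheavy}, there is some $Z$ with $\pi_Z>0$ and $\nu_{O_Z+H}(g)\ge0.8\,\beta_k$. Add a uniform point of $H$ to both random points in Lemma \ref{l:discrete}(a). This gives
$$
\nu_{Z+H}(U(Kr))\ge0.7\,\beta_k .
$$
So $Z+H$ would be heavy if its dimension exceeded $k$. By maximality, $V\subset V_Z$.

By (i) there are $x\in O_Z$ and $x'\in O_{Z'}$, for some $Z'\in\cZ_k$, with $a(x,x')>0$ and $D(x,x')\in V\subset V_Z$. Then $x'\in Z$, so $O_{Z'}\subset Z$, and Lemma \ref{l:discrete}(c) gives $Z'=Z$. Hence $x\sim x'$, contrary to $a(x,x')>0$. This proves \eqref{e:goal} and Theorem \ref{t:cover}. \qed

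\section{The quantitative theory}\label{s:quant}

By a \emph{mixture} we mean a finite convex combination $\nu=\sum_Yw_Y\nu_Y$. For a torsion variety $Z$, write $w(Z)=\sum_{Y\subset Z}w_Y$. The next theorem says that a mixture is equidistributed just above the scale $\delta$ unless some torsion variety carries more than its share at that scale.

\begin{theorem}\label{t:equi}
There is a constant $C_3$ with the following property. Let $0<\delta\le1/10$, and let $\nu$ be a mixture with $w(Z)\le\vol(Z)\delta^{\codim Z}$ for every torsion variety $Z$. Then, for every $L\ge\log(1/\delta)$,
$$
\Big|\nu(g)-\int_{\T^d}g\,\Big|\ll\frac1L\qquad\big(g\in\Lip(L^{C_3}\delta)\big).
$$
\end{theorem}

We begin with an upper bound for the density. Put $C_2=2C_1+1$.

\begin{lemma}\label{l:density}
Let $0<r\le1/10$ and $A>0$, and let $\nu$ be a mixture with $w(Z)\le A\vol(Z)r^{\codim Z}$ for all $Z$. Then, for $L\ge\log(1/r)$,
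$$
\nu\{x:\nu(B(x,r))>AL^{C_2}r^d\}\ll1/L .
$$
\end{lemma}

\begin{proof}
Call this set $U$. A $2r$-separated subset of $U$ has at most $(AL^{C_2}r^d)^{-1}$ points, so $|U(r)|\ll A^{-1}L^{-C_2}$. By Theorem \ref{t:cover} and the hypothesis, the $Y$ with $\nu_Y(U)\ge1/L$ have total weight $O(AL^{2C_1}|U(r)|)=O(1/L)$. The other $Y$ contribute at most $1/L$ to $\nu(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:equi}]
Take $C_3=2C_2+6$. We may assume that $L\le1/\delta$, since otherwise $g$ is constant up to $O(1/L)$. Let $T=L^{2C_2+4}$, let $M\gg L^{2C_2+3}$ be the number of primes $t\in(T,2T]$, and put
$$
F(x)=\frac1M\sum_tg(tx).
$$
Each function $x\mapsto g(tx)$ lies in $\Lip(L\delta)$. The measure $\nu_{Y^\delta}$ is invariant under all but $O(L)$ of these primes. So Lemma \ref{l:height} gives $\nu(g)=\nu(F)+O(1/L)$.

A non-zero $b\in\Z^d$ is divisible by at most $\log_2|b|$ primes. Hence, by the Cauchy--Schwarz inequality,
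$$
\Big\|F-\int g\,\Big\|_2^2=\frac1{M^2}\sum_{b\ne0}\Big|\sum_{t\mid b}\widehat g(b/t)\Big|^2
\le\frac1M\sum_{b\ne0}|\widehat g(b)|^2\log_2(2T|b|)\ll\frac LM .
$$
In the last step we used $\log|b|\le\log(1/\delta)+\delta^2|b|^2$ and $\sum|b|^2|\widehat g(b)|^2\ll\delta^{-2}$.

By Lemma \ref{l:density}, after removing a mass $O(1/L)$ from $\nu$ we have a measure that gives every ball of radius $\delta/2$ a mass at most $L^{C_2}\delta^d$. On such a ball $F$ varies by $O(1/L)$. Therefore
$$
\nu\Big(\Big|F-\int g\,\Big|\Big)\ll\frac1L+L^{C_2}\Big(\frac LM\Big)^{1/2}\ll\frac1L .\qedhere
$$
\end{proof}

\section{The metric theory}\label{s:metric}

Let $U_j$ be the union of the finite family $\cY_j$. Then $W(\psi)\subset\limsup U_j(2^{-j})$, and $U_j(2^{-j})$ can be covered by $O(2^{jd}c_j)$ balls of radius $2^{-j}$. This proves the convergence part of Theorem \ref{t:measure} and the upper bound in Theorem \ref{t:dim}. For the other two parts we need well-spread weights.

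\begin{lemma}\label{l:weights}
Let $\cY_j$ be non-empty and $\delta=2^{-j}$. There is a mixture of members of $\cY_j$ such that
$$
w(Z)\ll j^{C_1}c_j^{-1}\vol(Z)\,\delta^{\codim Z}\qquad\text{for all }Z.
$$
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_M$ be a maximal $\delta$-separated subset of $U_j$. By \eqref{e:twosided}, $M\delta^d\gg c_jj^{-C_1}$. For each $x_m$ choose a member of $\cY_j$ containing it, and add $1/M$ to the weight of that member. A torsion variety $Z$ contains $O(\vol(Z)\delta^{-\dim Z})$ of the $x_m$, which gives the bound.
\end{proof}

\subsection{Lebesgue measure}

Suppose that $\sum c_j=\infty$. Then $c_j\ge j^{-2}$ for infinitely many $j$. For large such $j$, the mixture $\nu$ of Lemma \ref{l:weights} satisfies the hypothesis of Theorem \ref{t:equi} at the scale $\delta'=j^{C_1+3}2^{-j}$. Indeed the hypothesis is trivial for $Z=\T^d$, and otherwise $\codim Z\ge1$.

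Apply that theorem with $L=j$ to $g=\min\{1,\dist(\cdot,U_j)/\rho_j\}$, where $\rho_j=j^{C_3}\delta'$. Since $\nu(g)=0$, we obtain
$$
|U_j(\rho_j)|=1-O(1/j).
$$
So almost every point lies in infinitely many of the sets $U_j(\rho_j)$. If $C=C_1+C_3+4$ and $j$ is large, then $\psi_i|\log\psi_i|^C\ge\rho_j$ whenever $2^{-j-1}<\psi_i\le2^{-j}$. Theorem \ref{t:measure} follows. \qed

\subsection{Hausdorff dimension}

Let $s^*$ be the right side in Theorem \ref{t:dim}. We may assume that $s^*>0$. Fix $0<s<s_1<s_2<s^*$. In this subsection constants may also depend on these numbers, and $\delta$ stands for $2^{-j}$. For infinitely many $j$, Lemma \ref{l:weights} gives a mixture $\nu_j$ with
$$
w_j(Z)\le j^{-1}\vol(Z)\,\delta^{s_2-\dim Z}\qquad\text{for all }Z.
$$

\emph{The limit measure.} Choose a torsion variety $Z_0$ of least dimension with $\limsup w_j(Z_0)>0$. Pass to a subsequence on which $w_j(Z_0)$ is bounded below, discard the $Y$ not contained in $Z_0$, and renormalise. For large $j$ we then have
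\begin{equation}\label{e:frostman}
w_j(Z)\le\vol(Z)\,\delta^{s_2-\dim Z}\qquad\text{for all }Z.
\end{equation}
In particular $k:=\dim Z_0\ge s_2$.

For fixed small $\eta$, the varieties $Y^\eta$ of Lemma \ref{l:height} lie in $Z_0$ and range over a finite set. By the minimality of $Z_0$, the $Y$ with $Y^\eta\ne Z_0$ have total weight $o(1)$. Letting $\eta\to0$ shows that $\nu_j\to\nu_{Z_0}$ weakly.

\emph{Small balls.} Let $r=\delta^\theta$ with $0<\theta\le1$. Since $w_j(Z)\le1\le\vol Z$, the bound \eqref{e:frostman} gives
$$
w_j(Z)\le w_j(Z)^\theta\le\vol(Z)\,r^{s_2-\dim Z}.
$$
Apply Lemma \ref{l:density} with $A=r^{s_2-d}$ and $L=r^{-\ve}$, where $\ve=(s_2-s_1)/C_2$. For all sufficiently small $r\ge\delta$ it gives
$$
\nu_j\{x:\nu_j(B(x,r))>r^{s_1}\}\ll r^\ve .
$$

Fix a small $r_0$, and remove these sets for all dyadic $r\in[\delta,r_0]$. The mass removed is $O(r_0^\ve)$. What remains gives a mass $O(r^{s_1})$ to every ball of radius $r\in[\delta,2r_0]$.

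Convolve what remains with a continuous probability density $\kappa_j$ on $V_{Z_0}$ that is $O(\delta^{-k})$ and is supported in $|z|\le\delta/4$. The resulting measure $\sigma_j$ has a continuous density with respect to $\nu_{Z_0}$, and its support lies in $U_j(\delta/2)$. Moreover
\begin{equation}\label{e:balls}
\sigma_j(B(x,r))\ll r^{s_1}\qquad(x\in\T^d,\ 0<r\le r_0).
\end{equation}
For $r<\delta$ this follows from $\delta^{s_1}(r/\delta)^k\le r^{s_1}$.

\emph{A measure on $W(\psi)$.} We finish with an energy argument of the type used by Persson and Reeve \cite{PR}. Write
$$
I(\sigma)=\iint\dist(x,y)^{-s}\,d\sigma(x)\,d\sigma(y).
$$
Let $f\nu_{Z_0}$ be a probability measure with $f\ge0$ continuous. Its energy is finite because $s<k$.

By \eqref{e:balls}, the pairs at distance less than $r_0$ contribute $O(\|f\|_\infty^2r_0^{s_1-s})$ to $I(f\sigma_j)$. We have $\sigma_j\le\nu_j*\kappa_j$, and $\nu_j*\kappa_j\to\nu_{Z_0}$ weakly. So the other pairs contribute at most $I(f\nu_{Z_0})+o(1)$ as $j\to\infty$. Also
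$$
\sigma_j(f)=1+O(\|f\|_\infty r_0^\ve)+o(1).
$$
Given $\eta>0$, choose $r_0$ small and then $j$ large, and normalise $f\sigma_j$. We obtain a probability measure $f'\nu_{Z_0}$, with $f'$ continuous, such that
$$
\operatorname{supp}f'\subset\operatorname{supp}f\cap U_j(2^{-j-1}),\qquad I(f'\nu_{Z_0})\le I(f\nu_{Z_0})+\eta .
$$
Start from $f=1$ and repeat this step with increasing $j$ and summable $\eta$. Any weak limit is a probability measure of finite energy. Its support lies in infinitely many of the sets $U_j(2^{-j-1})$, and hence in $W(\psi)$. So $\dim_{\rm H}W(\psi)\ge s$, and Theorem \ref{t:dim} is proved. \qed

\section{Two applications}\label{s:appl}

\subsection{Geometric progressions modulo primes}

\begin{lemma}\label{l:korobov}
Let $Q\ge2$, and let $\cY$ be the family of orbits making up the sets $\cK_p$ for $M\ge1$ primes $p\in[Q,2Q)$. Then $c(\cY,\delta)\gg\min\{1,MQ^2\delta^d\}$.
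\end{lemma}

\begin{proof}
Call $(p,\rho)$ \emph{good} if, for $1\le e<d$, no non-zero integer polynomial of degree at most $e$, with coefficients at most $\kappa p^{1/(e+1)}$ in absolute value, vanishes at $\rho$ modulo $p$. If $\kappa=\kappa(d)$ is small, then counting roots shows that at least half of all $\rho$ are good. Let $P$ be the union of the good orbits and put $n=MQ^2$, so that $\#P\asymp n$. We claim that
\begin{equation}\label{e:kor}
\#(P\cap Z)\ll\vol(Z)\,n^{k/d}\qquad(k=\dim Z).
\end{equation}
Summing \eqref{e:kor} over a cover gives $\sum\vol(Z)n^{-\codim Z/d}\gg1$, which implies the lemma.

The claim is trivial for $k=0$ and $k=d$. So let $1\le k<d$, and suppose that $Z$ meets $P$. The order of $Z$ is then $1$ or a prime, so $h:=h(Z)\le2\vol Z$. Regard $Z^\perp$ as a lattice of polynomials of degree less than $d$. If the orbit $(p,\rho)$ lies in $Z$, all these polynomials vanish at $\rho$ modulo $p$. Goodness and Minkowski's theorem give
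\begin{equation}\label{e:hlarge}
h\gg Q^{1-k/d}.
\end{equation}
Let $g$ be the primitive greatest common divisor of $Z^\perp$. Its degree is at most $k$, since $Z^\perp$ has rank $d-k$. Recall that the height of a factor of an integer polynomial of bounded degree is at most a constant times the height of the polynomial.

The good pairs with $p\mid g(\rho)$ contribute $O(MQ)$ points. If there is such a pair, then $g$ has height $\gg Q^{1/(k+1)}$, and so does every non-zero element of $Z^\perp$. Thus
$$
h\gg Q^{(d-k)/(k+1)}\ge Q^{2-3k/d}.
$$
The last inequality is equivalent to $d^2-(3k+2)d+3k^2+3k\ge0$. For $k=1$ the left side is $(d-2)(d-3)$, and for $k\ge2$ its discriminant $4-3k^2$ is negative. Since $M\ll Q$, we obtain $MQ\ll hn^{k/d}$.

For the remaining pairs, every polynomial in $\Lambda=g^{-1}Z^\perp$ vanishes at $\rho$ modulo $p$. This lattice has a basis of height $O(h)$ with no common complex zero. Taking a resultant shows that $p$ divides a fixed non-zero integer of size $O(h^C)$. So only $O(1+\log h/\log Q)$ primes occur.

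If $\Lambda$ does not vanish identically modulo $p$, there are at most $d$ values of $\rho$. By \eqref{e:hlarge}, such primes contribute
$$
\ll Q\,(1+\log h/\log Q)\ll hQ^{k/d}\le hn^{k/d}
$$
points. If $\Lambda$ does vanish identically modulo $p$, then $p^{d-k}$ divides the order of $Z$. So $k=d-1$ and $p$ is that order. This prime contributes at most $p^2\ll hQ\le hn^{k/d}$ points. This proves \eqref{e:kor}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:korobov}]
We may discard finitely many primes, and also the primes with $\psi(p)=0$. If none remain there is nothing to prove. Let $n_j$ be the sum of $p^2$ over the primes with $2^{-j-1}<\psi(p)\le2^{-j}$. Either one of these primes exceeds $2^{jd}$, or they lie in $O(j)$ dyadic intervals. In both cases Lemma \ref{l:korobov} gives
$$
\min\{2^{jd},n_j/j\}\ll2^{jd}c_j\le\min\{2^{jd},n_j\}.
$$
The dimension formula now follows from Theorem \ref{t:dim}.

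The statement about measure zero is the Borel--Cantelli lemma. For $\psi(p)=p^{-3/d}$, Lemma \ref{l:korobov} with $Q=2^{jd/3}$ and $M\gg Q/\log Q$ gives $c_j\gg1/j$ for large $j$. Theorem \ref{t:measure} then gives the statement about full measure.
\end{proof}

\subsection{A sieve in projective space}

\begin{proof}[Proof of Corollary \ref{c:sieve}]
Put $Q=(B/\delta)^{1/2}$. Let $P$ be the set of points $av/p\in\T^d$ with $v\in\mathcal A$, $p\in(Q,2Q]$ prime and $0<a<p$. By hypothesis $\#P\ll AQ^{n+2}$.

The open intervals of radius $1/(8Q^2)$ about the fractions $a/p$ are disjoint, and their total length is $\gg1/\log Q$. If $\theta$ lies in one of them, then $\theta v\in P(\delta)$. Hence each circle $\R v/\Z v$ has a proportion $\gg1/\log Q$ of its length in $P(\delta)$. By Theorem \ref{t:cover}, these circles are covered by torsion varieties $Z$ with
$$
\sum_Z\vol(Z)\,\delta^{\codim Z}\ll(\log Q)^{2C_1}\delta^d\,\#P .
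$$
A torsion variety containing one of the circles contains $0$, so it is a subtorus, and $\vol Z=h(V_Z)$. The spaces $V_Z$ have the required property.
\end{proof}

The logarithms in our results enter through \eqref{e:primes} and \eqref{e:gap}. We have no example showing that they are needed in Theorem \ref{t:measure}, and so the following question remains open.

\medskip
\noindent\textbf{Problem.} Suppose that $W(\psi)$ does not have full measure. Must there be pairs $(Z_l,\delta_l)$ with $\delta_l\to0$ and $\sum_l\vol(Z_l)\delta_l^{\codim Z_l}<\infty$, such that for every $i$ some $l$ satisfies $Y_i\subset Z_l$ and $\psi_i\le\delta_l$?

\end{document}
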